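\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\calclayout

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mP}{{\mathbb P}}

\title[Singularities of Borel orbit closures]
{On the singularities of Borel orbit closures in spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be the closure of an orbit of a Borel subgroup $B$ in a
complex spherical $G$-variety. We give a short proof that $Y$ has
rational singularities if it is multiplicity-free. No restriction is
placed on $G$, and $Y$ may contain $G$-orbits. The proof filters the
regular representation of $B$ by dual Demazure modules, and treats
each layer by invariant theory. It also shows that the normalization
of an arbitrary $B$-orbit closure has rational singularities.
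\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a complex connected reductive group with Borel subgroup
$B$, and let $X$ be a spherical $G$-variety: $X$ is normal and $B$ has
a dense orbit in it. The closures of $B$-orbits in $X$ generalize
Schubert varieties, but they need not be normal or Cohen-Macaulay.
Brion singled out among them the multiplicity-free ones, whose
definition is recalled in Section 2. The main result of \cite{B1}
(Theorem 3) asserts that a multiplicity-free orbit closure $Y$ has
rational singularities, provided that no simple normal subgroup of $G$
of type $G_2$, $F_4$ or $E_8$ has a fixed point in $X$.

\smallskip

The argument of \cite{B1} enlarges the group, builds a special
completion of $X$, passes to an affine cone, and then runs a
descending induction modelled on Seshadri's \cite{Se}. The induction
shows that the locus of bad points of $Y$ is $G$-stable. This is
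enough when $Y$ contains no $G$-orbit, but the step meant to remove
that assumption fails. Brion reports the error for the published
version \cite{B2} in \cite{B3} \S 3, Remark 3, and credits its
discovery to Zwara; see also the example that ends this paper. The
later forms of the induction, due to Brion \cite{B3} and, for
subvarieties of flag varieties, to Larson \cite{L}, remain within the
case where no $G$-orbit is contained in $Y$. Achinger and Perrin
\cite{AP} go beyond it for certain products of two flag varieties. We
know of no earlier complete proof of the statement as it stands in
\cite{B1}.

\smallskip

In this note we prove that statement for all spherical varieties,
without the proviso on exceptional groups. The same proof shows that
the normalization of any $B$-orbit closure has rational singularities,
which answers a question from the introduction of \cite{B1}. Both
results are in Theorem \ref{main}.

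\smallskip

The idea is as follows. Take $X$ projective, and let $Z$ be a
resolution of $Y$. The cohomology of a line bundle on $Z$ is its
$B$-equivariant cohomology with coefficients in the regular
representation $\mC[B]$. By a theorem of van der Kallen, $\mC[B]$ is
filtered by dual Demazure modules. Each layer contributes the
$G$-invariant cohomology of a line bundle pulled back from
$X\times G/B$. Since $G$ has only finitely many orbits in that
product, invariant theory reduces the required vanishing to that of
$H^i(\cO)$ on a unirational variety. Normality then comes down to
extracting an $n$-th root of a $B$-eigenvector, which is a computation
on the projective line.

\smallskip

Thus there is no enlargement of the group, no special completion and
no induction on singularities, and the $G$-orbits inside $Y$ need no
separate treatment. We do not use that $X$ has rational singularities.
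We do use the classical theory of Schubert varieties and two general
theorems on quotients; when $Y$ contains no $G$-orbit, Brion's
induction manages without these. The results we quote are stated in
Section 1. Section 2 contains two elementary lemmas on minimal
parabolic subgroups, and Section 3 a vanishing lemma. The theorem is
deduced in Section 4.

\smallskip

The use of $B$-cohomology with coefficients in dual Demazure modules
goes back to Polo \cite{P} and van der Kallen \cite{vdK}. Functors
close to those of Section 4, and a cohomological counterpart of Lemma
\ref{tower} (ii), appear in \cite{B4}. The study of a minimal
parabolic subgroup through orbits on a projective line, as in Lemma
\ref{root}, is that of Richardson and Springer \cite{RS} and Knop
\cite{K}.

\medskip

\noindent
{\sl Notation.} Varieties are complex and irreducible, and modules
over algebraic groups are rational. Passing to a finite cover, we
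assume that $G$ is the product of a torus and a simply connected
semisimple group. A {\sl minimal parabolic subgroup} is a subgroup
$P\supset B$ with $P/B\cong\mP^1$. Powers of line bundles are tensor
powers, and a pull-back of a line bundle is often denoted by the same
letter. A {\sl resolution} of a projective $B$-variety $Y$ is a
birational $B$-morphism $\varphi:Z\to Y$ with $Z$ smooth and
projective; these exist by functorial resolution of singularities. The
singularities of $Y$ are {\sl rational} if $\varphi_*\cO_Z=\cO_Y$ and
$R^i\varphi_*\cO_Z=0$ for $i\geq 1$.

\section{Results from the literature}

Only the first of the following results concerns spherical varieties.

\medskip

\noindent
(A) {\sl A spherical variety contains finitely many $B$-orbits. Its
$G$-orbit closures are normal, hence spherical.} See \cite{Ti},
\S\S 15 and 25.

\medskip

Let $S\subseteq G/B$ be a Schubert variety and let $N$ be a globally
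generated $G$-linearized line bundle on $G/B$. The $B$-module
$H^0(S,N)$ is called a {\sl dual Demazure module}. There are minimal
parabolic subgroups $P_1,\ldots,P_\ell$ such that multiplication
defines a resolution
$$
\tilde S=P_1\times^B\cdots\times^B P_\ell/B\to S,
$$
the Bott-Samelson resolution.

\medskip

\noindent
(B) {\sl We have $H^0(\tilde S,N)=H^0(S,N)$, and
$H^i(\tilde S,N)=H^i(G/B,N)=0$ for $i\geq 1$.} See \cite{J}, II.4.5
and II.14.15.

\medskip

\noindent
(C) {\sl The regular representation $\mC[B]$ is the union of a chain
of submodules $0=E_0\subset E_1\subset\cdots$ whose successive
quotients are dual Demazure modules.}

\smallskip

This is due to van der Kallen, \cite{vdK} Theorem 1.13; a geometric
proof is in \cite{BP} \S 4. These sources filter $\mC[B]$ as a
$B\times B$-module, for semisimple $G$. Our formulation follows by
forgetting one of the two actions; a central torus only contributes a
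direct sum of characters.

\medskip

For a $G$-linearized line bundle $M$ on a projective $G$-variety $V$,
let $V^{ss}(M)$ be the set of points at which some invariant section
of a positive power of $M$ is non-zero.

\medskip

\noindent
(D) {\sl Let $V$ be a smooth projective $G$-variety with
$G$-linearized line bundles $M$ and $A$, where $M$ is globally
generated and $A$ is ample. If $V^{ss}(M)$ is empty, then
$H^i(V,M)^G=0$ for all $i$. For large $k$, the set
$V'=V^{ss}(M^k\otimes A)$ lies in $V^{ss}(M)$; if $V'$ is not empty,
then $H^i(V,M)^G=H^i(V',M)^G$ for all $i$.}

\smallskip

This is Teleman's quantization theorem \cite{Te}. Apply Lemma (1.2)
there, with the last paragraph of its proof, to the morphism from $V$
to projective space defined by $M$; then use Proposition (2.11)(a) in
the form given in Remark (2.12)(i).

\medskip

\noindent
(E) {\sl A good quotient of a smooth variety by $G$ has rational
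singularities.} This is Boutot's theorem \cite{Bo}.

\section{Orbit closures and minimal parabolic subgroups}

Let $Y$ be a $B$-orbit closure in a spherical variety $X$, with open
orbit $Y^0$. For a minimal parabolic subgroup $P$, the set $PY$ is
closed, irreducible and $B$-stable, hence a $B$-orbit closure by (A).
One says that $P$ {\sl raises} $Y$ if $PY\neq Y$. Some $P$ does so
unless $Y$ is $G$-stable.

\medskip

\noindent
{\sl Definition} (\cite{B1}, \cite{B3}). The orbit closure $Y$ is
{\sl multiplicity-free} if, for each $P$ raising $Y$, the morphism
$P\times^B Y\to PY$ is birational and $PY$ is multiplicity-free.

\medskip

This is a recursion on the codimension of $Y$. In the language of
\cite{B1}, it says that no oriented path starting at $Y$ has a double
edge.

Assume that $X$ is projective. Let $\varphi:Z\to Y$ be a resolution
and let $P_1,\ldots,P_\ell$ be any minimal parabolic subgroups. Put
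$$
Z_0=Z,\quad Y_0=Y,\quad Z_j=P_j\times^B Z_{j-1},\quad Y_j=P_jY_{j-1}.
$$
Then $\varphi$ induces surjective $B$-morphisms
$\varphi_j:Z_j\to Y_j$.

\begin{lemma}\label{tower}
(i) Each $Z_j$ contains a closed unirational subvariety $F_j$ such
that $\varphi_j(F_j)$ is a point and $BF_j$ is dense in $Z_j$.

\noindent
(ii) If $Y$ is multiplicity-free, then so is $Y_j$, and the field
$\mC(Z_j)$ is purely transcendental over $\mC(Y_j)$.
\end{lemma}

\begin{proof}
(i) Let $F_0$ be a point above $Y^0$. Given $F_{j-1}$ with image $y$,
let $K$ be the identity component of the stabilizer of $y$ in $P_j$.
Since $B$ has finitely many orbits in $P_jy$, some double coset $BpK$
is dense in $P_j$. Let $F_j$ be the closure of the image of
$pK\times F_{j-1}$ in $Z_j$. It is mapped to the point $py$, and it is
unirational because $K$ is a rational variety. The closure of $BF_j$
contains the image of $P_j\times F_{j-1}$. This is also the image of
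$P_j\times BF_{j-1}$, which is dense.

(ii) The first assertion holds by definition. For the second, factor
$\varphi_j$ as
$$
P_j\times^B Z_{j-1}\to P_j\times^B Y_{j-1}\to Y_j.
$$
Over an affine line in $P_j/B$, the first map is
${\rm id}\times\varphi_{j-1}$. The second map is birational if $P_j$
raises $Y_{j-1}$; otherwise it is the projection
$\mP^1\times Y_j\to Y_j$. Now use induction on $j$.
\end{proof}

\begin{lemma}\label{root}
Assume that $Y$ is multiplicity-free and that $GY=X$. Let $L$ be a
$G$-linearized line bundle on $X$ and let $f\in H^0(X,L^n)$ be a
$B$-eigenvector, where $n\geq 1$. If $f|_Y$ is the $n$-th power of a
non-zero rational section of $L|_Y$, then $f$ is the $n$-th power of a
$B$-eigenvector in $H^0(X,L)$.
\end{lemma}

\begin{proof}
Write $f|_Y=s^n$. For $b\in B$, the rational function $(b\cdot s)/s$
has constant $n$-th power, hence is constant. So $s$ is a
$B$-eigenvector of some weight $\chi$, and $f$ has weight $\chi^n$. If
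$Y=X$, then $s$ is regular since $X$ is normal, and we are done.
Otherwise choose $P$ raising $Y$. By induction on the codimension, it
suffices to show that $f|_{PY}$ is the $n$-th power of a rational
section.

For $y\in Y^0$ we have $f(y)\neq 0$. Consider the function on $P$
$$
h_y(p)=(p^{-1}\cdot f)(y)/f(y).
$$
It satisfies $h_y(bp)=\chi(b)^{-n}h_y(p)$. So it is a section of the
$n$-th power of a line bundle on $B\backslash P\cong\mP^1$, whose
degree $m\geq 0$ does not depend on $y$. This section vanishes at $Bp$
if and only if $f(py)=0$.

We claim that it vanishes at one point at most. The orbits of the
stabilizer $P_y$ in $B\backslash P$ correspond to the $B$-orbits in
$Py$, so one of them is open. The complement of this orbit has at most
two points, because the identity component of $P_y$ fixes them and
acts non-trivially on $\mP^1$. The base point lies in the complement,
since $P$ raises $Y$; there $h_y$ takes the value $1$. And $h_y$ has
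no zero in the open orbit, since $f$ has none in $(PY)^0$. The claim
follows.

Let $u:\mA^1\to P$ be a root subgroup not contained in $B$. By the
claim,
$$
h_y(u(t))=(1+c(y)t)^{nm}
$$
for some $c(y)\in\mC$, which we take to be $0$ if $m=0$. The
coefficient of $t$ shows that $c$ is a regular function on $Y^0$. Now
pull $f$ back under
$$
\mA^1\times Y^0\to PY,\quad (t,y)\mapsto u(t)y.
$$
The linearization identifies the result with
$h_y(u(t))f(y)=\bigl((1+c(y)t)^m s(y)\bigr)^n$. This is an $n$-th
power, and the map is birational because $Y$ is multiplicity-free.
\end{proof}

\section{Invariant cohomology of line bundles}

\begin{lemma}\label{vanish}
Let $M$ be a globally generated $G$-linearized line bundle on a smooth
projective $G$-variety $V$. Assume that $V$ contains a closed
unirational subvariety $F$ such that $GF$ is dense and $M|_F$ is
trivial. Then:

\noindent
(i) $\dim H^0(V,M^n)^G\leq 1$ for all $n\geq 1$.

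\noindent
(ii) $H^i(V,M)^G=0$ for all $i\geq 1$.
\end{lemma}

\begin{proof}
(i) An invariant section is determined by its restriction to $F$, and
$H^0(F,M^n)$ is a line.

(ii) By (D), we may assume that some positive power $M^n$ has a
non-zero invariant section $f$. By (i), $V^{ss}(M)$ is the set where
$f\neq 0$; it contains $F$.

We may also assume that some ample $G$-linearized line bundle $A$ has
a non-zero invariant section. Indeed, let $A_0$ be very ample and
$G$-linearized, and let $\mP$ be the projective space with
$H^0(\mP,\cO(1))=H^0(V,A_0)^*$. Replace $V$ and $F$ by $V\times\mP$
and $F\times\mP$, which does not change the cohomology of $M$, and
take $A=A_0\boxtimes\cO(1)$. The set $V'$ in (D) is then non-empty, so
that $H^i(V,M)^G=H^i(V',M)^G$.

View $f$ as a function on the total space of $M^{-1}$. The locus
$(f=1)$ is a $G$-equivariant cyclic \'etale cover of $V^{ss}(M)$, and
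$M$ is an equivariant direct summand of the direct image of its
structure sheaf. So it suffices to show that $H^i(C,\cO_C)^G=0$ for
each connected component $C$ of the preimage of $V'$.

The cover has a section over $F$, where $M$ is trivial and $f$ is
constant. Hence the dominant map $G\times F\to V^{ss}(M)$ lifts to it.
The Galois group permutes the components transitively, so they are all
unirational, and so is $C$. Since $C$ is finite over $V'$, it has a
good quotient $Q$, which is finite over the projective variety
$V'/\!/G$. Thus $Q$ is projective and unirational, and its
singularities are rational by (E). If $\tilde Q\to Q$ is a projective
desingularization, then
$$
H^i(C,\cO_C)^G=H^i(Q,\cO_Q)=H^i(\tilde Q,\cO_{\tilde Q}).
$$
The last group is zero for $i\geq 1$ by Hodge symmetry, as a smooth
projective unirational variety has no non-zero holomorphic $i$-form.
\end{proof}

\section{Cohomology and singularities of orbit closures}

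\begin{theorem}\label{coh}
Let $X$ be a projective spherical variety, $Y$ a $B$-orbit closure in
$X$, and $\varphi:Z\to Y$ a resolution. Let $L$ be a globally
generated $G$-linearized line bundle on $X$.

\noindent
(i) We have $H^i(Z,L)=0$ for all $i\geq 1$.

\noindent
(ii) If $Y$ is multiplicity-free and $GY=X$, then
$\varphi^*:H^0(X,L)\to H^0(Z,L)$ is surjective.
\end{theorem}

\begin{proof}
A $B$-module $E$ defines a $G$-linearized quasi-coherent sheaf
$\underline{E}$ on $G/B$. The variety $G\times^B Z$ maps to $G/B$, and
also to $X$ by $[g,z]\mapsto g\varphi(z)$. Pulling back
$\underline{E}$ and $L$, we put
$$
\cH^i(E)=H^i(G\times^B Z,L\otimes\underline{E})^G.
$$
These functors turn short exact sequences into long ones, and commute
with increasing unions. We have $\cH^0(E)=(H^0(Z,L)\otimes E)^B$, so
that $\varphi^*$ defines a natural map
$$
\rho_E:(H^0(X,L)\otimes E)^B\to\cH^0(E).
$$
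For $E=\mC[B]$, the pull-back of $\underline{E}$ is the direct image
of the structure sheaf under the affine morphism
$G\times Z\to G\times^B Z$. Therefore
$$
\cH^i(\mC[B])=(\mC[G]\otimes H^i(Z,L))^G=H^i(Z,L),
$$
and $\rho_{\mC[B]}$ is the map in (ii). We first study $\cH^i(E)$ and
$\rho_E$ for a dual Demazure module $E=H^0(S,N)$, and then pass to
$\mC[B]$.

\medskip

\noindent
{\sl Step 1: $\cH^i(E)=0$ for $i\geq 1$.}
Let $\tilde S=P_1\times^B\cdots\times^B P_\ell/B$ be as in Section 1.
Consider the smooth projective $G$-variety
$V=G\times^B(Z\times\tilde S)$ and the $G$-morphism
$$
\psi:V\to X\times G/B,\quad
[g,z,[p_1,\ldots,p_\ell]]\mapsto(g\varphi(z),\,gp_1\cdots p_\ell B).
$$
Put $M=\psi^*(L\boxtimes N)$. The projection $V\to G\times^B Z$ is a
locally trivial fibration with fiber $\tilde S$. By (B), the direct
image of $M$ is $L\otimes\underline{E}$ and its higher direct images
vanish. Thus
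$$
\cH^i(E)=H^i(V,M)^G.
$$
Next consider the second component $V\to G/B$ of $\psi$. Its fiber at
the base point is the $B$-variety
$Z_\ell=P_\ell\times^B\cdots\times^B P_1\times^B Z$ of Section 2,
embedded by
$$
[q_\ell,\ldots,q_1,z]\mapsto
[q_\ell\cdots q_1,z,[q_1^{-1},\ldots,q_\ell^{-1}]].
$$
So $V\cong G\times^B Z_\ell$, and $\psi$ restricts to $\varphi_\ell$
on $Z_\ell$. The subvariety $F_\ell$ of Lemma \ref{tower} (i) is
contracted by $\psi$, and $GF_\ell$ is dense in $V$. Hence Lemma
\ref{vanish} applies to $V$ and $M$, and gives the vanishing.

\medskip

\noindent
{\sl Step 2: under the assumptions of (ii), $\rho_E$ is surjective.}
The map
$$
\psi^*:H^0(X\times G/B,L\boxtimes N)^G\to H^0(V,M)^G=\cH^0(E)
$$
factors through $\rho_E$, by restriction to $X\times S$. So it
suffices to show that any non-zero $\sigma\in H^0(V,M)^G$ lies in its
image.

Since $L\boxtimes N$ is globally generated, the ring
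$\bigoplus_{n\geq 0}H^0(V,M^n)$ is finite over the ring of sections of
the powers of $L\boxtimes N$. This gives an equation
$$
\sigma^d+\psi^*(f_1)\sigma^{d-1}+\cdots+\psi^*(f_d)=0,
$$
where $f_n$ is a section of $(L\boxtimes N)^n$. Projecting onto
invariants, we may take all $f_n$ to be $G$-invariant. Some
$\psi^*(f_n)$ is non-zero, and by Lemma \ref{vanish} (i) it is
proportional to $\sigma^n$.

Restrict to the fibers over the base point of $G/B$, and choose a
basis of the fiber of $N$ there. Then $\sigma$ becomes a non-zero
$B$-eigenvector $\sigma_0\in H^0(Z_\ell,L)$, and
$\sigma_0^n=\varphi_\ell^*f$ for a $B$-eigenvector $f\in H^0(X,L^n)$.
By Lemma \ref{tower} (ii), $\mC(Y_\ell)$ is algebraically closed in
$\mC(Z_\ell)$. So $\sigma_0$ comes from a rational section of $L$ on
$Y_\ell$, with $n$-th power $f|_{Y_\ell}$. Lemma \ref{root}, applied
to $Y_\ell$, yields a $B$-eigenvector $s\in H^0(X,L)$ with $s^n=f$.
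After multiplying $s$ by a root of unity, we have
$\varphi_\ell^*s=\sigma_0$. In particular, $s$ has the same weight as
$\sigma_0$. Hence it extends to a $G$-invariant section of
$L\boxtimes N$, whose pull-back is $\sigma$.

\medskip

\noindent
{\sl Step 3: passage to $\mC[B]$.}
Let $(E_m)$ be the filtration in (C). By Step 1 and the long exact
sequences, $\cH^i(E_m)=0$ for all $m$ and all $i\geq 1$. Taking the
union proves (i).

For (ii), note first that (B) gives, for $E=H^0(S,N)$,
$$
H^1(G/B,\underline{E})=H^1(G\times^B\tilde S,N)=H^1(G/B,N)=0,
$$
because the product map $G\times^B\tilde S\to G/B$ is a tower of
$\mP^1$-bundles. Hence $H^1(G/B,\underline{E_m})=0$ for all $m$. It
follows that the functor
$$
R(E)=(H^0(X,L)\otimes E)^B
=(H^0(X,L)\otimes H^0(G/B,\underline{E}))^G
$$
gives a commutative diagram with exact rows
$$
\begin{matrix}
0&\to&R(E_{m-1})&\to&R(E_m)&\to&R(E_m/E_{m-1})&\to&0\\
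&&\downarrow&&\downarrow&&\downarrow&&\\
0&\to&\cH^0(E_{m-1})&\to&\cH^0(E_m)&\to&\cH^0(E_m/E_{m-1})&\to&0.
\end{matrix}
$$
The right vertical map is surjective by Step 2, and the left one by
induction on $m$. So the middle one is surjective too. Taking the
union proves (ii).
\end{proof}

\begin{theorem}\label{main}
Let $Y$ be a $B$-orbit closure in a spherical $G$-variety $X$. Then
the normalization of $Y$ has rational singularities. If $Y$ is
multiplicity-free, then $Y$ is normal, and hence has rational
singularities.
\end{theorem}

\begin{proof}
By (A) we may replace $X$ by $GY$. By Sumihiro's theorem \cite{Su},
$X$ is covered by $G$-stable open subsets which embed equivariantly
into projective spaces. Each of them is open in the normalization of
its closure, a projective spherical variety. Our assertions are local,
and multiplicity-freeness depends only on the intersection of $Y$ with
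the open $G$-orbit. So we may assume that $X$ is projective.

Let $\varphi:Z\to Y$ be a resolution, and let $L$ be a large power of
an ample $G$-linearized line bundle on $X$. Then each sheaf
$L\otimes R^i\varphi_*\cO_Z$ is globally generated and has no higher
cohomology, so its space of sections is $H^i(Z,L)$. Theorem \ref{coh}
(i) gives $R^i\varphi_*\cO_Z=0$ for $i\geq 1$. Since $\varphi$ factors
through the normalization, which is finite over $Y$, the first
assertion follows. If $Y$ is multiplicity-free, then by Theorem
\ref{coh} (ii) the sheaf $L\otimes\varphi_*\cO_Z$ is generated by
sections of its subsheaf $L\otimes\cO_Y$. Hence
$\varphi_*\cO_Z=\cO_Y$.
\end{proof}

\noindent
{\sl Remark.} Let $G/H$ be spherical. An $H$-orbit closure in $G/B$
and the corresponding $B$-orbit closure in $G/H$ have the same
preimage in $G$ up to inversion, and this preimage is smooth over
both. So Theorem \ref{main} holds for $H$-orbit closures in the flag
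variety as well.

\medskip

We close by showing why the $G$-orbits contained in $Y$ cannot be
handled as in \cite{B1}. There $X$ is an affine cone with vertex $0$,
and $C$ is a finite $\mC[Y]$-module with a compatible action of the
stabilizer of $Y$ in $G$. Lemma 9 of \cite{B1} states that $C$ is
supported at $0$ whenever $H^0(P/B,\underline{C})$ is so for every $P$
raising $Y$.

\medskip

\noindent
{\sl Example.} Let $G={\rm GL}(3)\times{\rm GL}(3)$ act on the space
$X$ of $3\times 3$ matrices. Let $\delta$ be the $2\times 2$ minor
which is a $B$-eigenvector. The multiplicity-free divisor
$Y=(\delta=0)$ contains the $G$-stable variety $X'$ of matrices of
rank at most $1$. Put $C=\mC[X']\otimes\mC\delta$. If $P$ raises $Y$,
then $\mC\delta$ is the $B$-stable line in a simple $P$-module of
dimension $2$, and so
$$
H^0(P/B,\underline{C})=\mC[X']\otimes H^0(\mP^1,\cO(-1))=0.
$$
But the support of $C$ is all of $X'$.

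\end{document}
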